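\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsfonts}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{density}{Density lemma}

\newcommand\R{{\mathbb R}}
\newcommand\tw{\tilde\omega}
\newcommand\tg{\tilde g}
\newcommand\G{{\mathcal G}}
\newcommand\Lie{{\mathcal L}}

\title[The Calabi--Yau equation in almost K\"ahler geometry]
{The Calabi--Yau equation in almost K\"ahler geometry: Nilmanifolds and stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the Calabi--Yau equation, for an arbitrary volume form, on the Kodaira--Thurston manifold and on every other $4$-dimensional nilmanifold with an invariant almost K\"ahler structure. We also prove the a priori estimates conjectured by Donaldson for all almost K\"ahler structures in a neighbourhood of any K\"ahler surface, the neighbourhood being independent of the volume form. Both results come from a theorem valid on every compact almost K\"ahler $4$-manifold, which gives a uniform bound for the scalar potential, a spectral gap and higher integrability of the solutions.
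\end{abstract}

\maketitle

\section{Introduction}
An {\em almost K\"ahler structure} on a compact connected $4$-manifold $M$ consists of a symplectic form $\omega$ and an almost complex structure $J$ which are {\em compatible}, in the sense that $g=\omega(\cdot,J\cdot)$ is a Riemannian metric. Given $F\in C^\infty(M)$ such that
\begin{equation}\label{norm}
\int_Me^F\omega^2=\int_M\omega^2\,,
\end{equation}
the {\em Calabi--Yau equation} asks for a symplectic form $\tw$, compatible with $J$, satisfying
\begin{equation}\label{CY}
\tw^2=e^F\omega^2\,,\qquad [\tw]=[\omega]\,.
\end{equation}
When the Nijenhuis tensor $N$ of $J$ vanishes, \eqref{CY} is solved by Yau's theorem \cite{Y}. Donaldson \cite{Do} conjectured that Yau's estimates do not need integrability, that is, that the following always holds:
\begin{enumerate}
\item[(D)] the solutions to \eqref{CY} are bounded in $C^\infty$ in terms of $(\omega,J)$ and of $C^\infty$-bounds for $F$.
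\end{enumerate}
(In \cite{Do,TWY} the reference form is only required to tame $J$. For fixed $J$ and fixed class this makes no difference, since a class containing a solution contains a compatible form.) Property (D) yields a solution for every $F$ under the linear condition
\begin{enumerate}
\item[(H)] the space $\mathcal Z_J^-$ of closed $J$-anti-invariant $2$-forms has dimension $b^+(M)-1$,
\end{enumerate}
which is automatic if $b^+(M)=1$.

Weinkove \cite{W} proved the estimates when $N$ is smaller than a constant {\em depending on $F$}. Tosatti, Weinkove and Yau \cite{TWY} proved (D) under a curvature positivity assumption, satisfied near the Fubini--Study structure, and reduced the general case to an integral bound for a potential (see also \cite{GP}). The standard non-K\"ahler test case is the Kodaira--Thurston manifold, where the equation was solved for $T^2$-invariant $F$ by Tosatti and Weinkove \cite{TW} and for $S^1$-invariant $F$ by Buzano, Fino and Vezzoni \cite{BFV2}. Other torus bundles, again with $T^2$-invariant data, are treated in \cite{FLSV,BFV1}. A proof of the whole conjecture is claimed in the preprint \cite{WZZZ}; we have not verified it and make no use of it.

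Our first theorem removes every symmetry assumption on the volume form. As usual, a tensor on a nilmanifold $\Gamma\backslash G$ is called {\em invariant} if it lifts to a left-invariant tensor on $G$.

\begin{theorem}[Nilmanifolds]\label{nil}
Let $M$ be a compact $4$-dimensional nilmanifold, $J$ an invariant almost complex structure and $\omega$ a compatible symplectic form. Then {\rm (D)} holds, and \eqref{CY} has a unique smooth solution for every $F\in C^\infty(M)$ satisfying \eqref{norm}.
\end{theorem}

The second one says that Yau's theorem survives a small perturbation of the K\"ahler structure, for all volume forms at once and with no assumption on the curvature.

\begin{theorem}[Stability]\label{stab}
Every K\"ahler structure on a compact $4$-manifold has a $C^\infty$-neighbourhood $\mathcal U$, in the space of almost K\"ahler structures, all of whose elements satisfy {\rm (D)}. If $(\omega,J)\in\mathcal U$ satisfies {\rm (H)}, for instance if $b^+(M)=1$, then \eqref{CY} has a unique smooth solution for every $F\in C^\infty(M)$ satisfying \eqref{norm}.
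\end{theorem}

The strategy resembles that of the stability theorem of Bedulli and Vezzoni for their Calabi-type flow \cite{BV}. They reduce an equation for forms in a fixed class to a scalar one. They then observe that the derivative of a solution along a symmetry (time translation) solves the linearized equation, and control it by the spectral gap of a symmetric operator, the remaining terms being small relative to that operator. We use similar ingredients far from any known solution, with right-invariant vector fields in the role of time translation. Two new points arise. The scalar reduction is not exact, and we have to show that its remainder is bounded (section \ref{secred}). Moreover, the spectral gap is needed for the unknown metric rather than for the background.

Given a solution $\tw$ to \eqref{CY}, let $\tg$ be its metric, let $dV=\omega^2/2$, and define the {\em trace} $S$ and the {\em potential} $\varphi$ by
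$$
\tw\wedge\omega=S\,dV\,,\qquad \Delta_g\varphi=S-2\,,\qquad \int_M\varphi\,dV=0\,.
$$
Throughout the paper $C_0,c_0$ denote positive constants which depend only on $(\omega,J)$ and can be chosen uniformly on a $C^\infty$-neighbourhood of it, while $C,c$ may also depend on an upper bound for $\|F\|_{C^2}$.

\begin{theorem}[A priori estimates]\label{general}
On any compact almost K\"ahler $4$-manifold the solutions to \eqref{CY} have the following properties.
\begin{enumerate}
\item[1.] $\|\varphi\|_{C^0}\leq C$.
\item[2.] $\int_Mf^2S\,dV\leq C\int_M|df|^2_{\tg}\,dV$ for every smooth $f$ with $\int_Mf\,dV=0$.
\item[3.] $\int_MS^{1+p}\,dV\leq C$ for every $p\in(0,4]$ such that $p\,\|N\|_{C^1}^2\leq c_0$.
\item[4.] For every $q>2$, $\sup_MS$ is bounded in terms of $(\omega,J)$, $q$ and upper bounds for $\|F\|_{C^2}$ and $\int_MS^q\,dV$.
\end{enumerate}
\end{theorem}

We do not prove (D) in general. What is missing is the passage from the exponent in part 3 to the exponent in part 4, and section \ref{secappl} carries it out in the cases of theorems \ref{nil} and \ref{stab}.

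\section{Preliminaries on the Calabi--Yau equation}\label{secprel}
Functions are integrated over $M$ with respect to $dV$, and norms without a subscript refer to $g$. For a $1$-form $\alpha$ we set $J\alpha=-\alpha\circ J$, and $d^cu=Jdu$. The self-dual forms of $g$ are spanned by $\omega$ and the $J$-anti-invariant forms. With $N(X,Y)=[JX,JY]-J[JX,Y]-J[X,JY]-[X,Y]$, the self-dual part of $dd^cu$ is
\begin{equation}\label{ddc}
(dd^cu)^+=\tfrac12(\Delta_gu)\,\omega+\tfrac12\,d^cu\circ N\,.
\end{equation}
The Green function $\G$ of $-\Delta_g$, normalized to have average zero, satisfies
\begin{equation}\label{green}
c_0\,d(x,y)^{-2}-C_0\leq\G(x,y)\leq C_0\,d(x,y)^{-2}\,,\qquad |\nabla\G(x,y)|\leq C_0\,d(x,y)^{-3}\,,
\end{equation}
where $d$ is the distance of $g$. Note that $\varphi(x)=-\int\G(x,\cdot)S$.

Let $\tw$ solve \eqref{CY} and let $\lambda_1,\lambda_2$ be its eigenvalues with respect to $\omega$. Then $S=\lambda_1+\lambda_2$ and $\lambda_1\lambda_2=e^F$, so $S\geq c$. Also $\int S=2\,{\rm Vol}_g(M)$. We define a scalar product $h$ on $1$-forms and an operator $L$ by
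$$
\alpha\wedge J\alpha'\wedge\tw=h(\alpha,\alpha')\,dV\,,\qquad dd^cu\wedge\tw=(Lu)\,dV\,.
$$
Thus $h=e^F\tg^{-1}$ and $L=e^F\Delta_{\tg}$. The eigenvalues of $h$ are $\lambda_1,\lambda_2$, each counted twice, and
\begin{equation}\label{h}
cS^{-1}|\alpha|^2\leq|\alpha|_h^2\leq S|\alpha|^2\,,\qquad \int v\,Lu=-\int h(du,dv)\,.
\end{equation}

We rely on the following result of Tosatti, Weinkove and Yau (see \cite[lemma 3.2 and sections 4, 5]{TWY}, and \cite{W}).

\begin{theorem}\label{TWY}
The solutions to \eqref{CY} satisfy
\begin{equation}\label{logS}
L\log S\geq-AS-C\,,
\end{equation}
where $A\geq0$ is bounded in terms of $N$ and of the curvature of the canonical connection of $(g,J)$, so that $A\leq C_0$. Moreover, an upper bound for $S$ and $C^\infty$-bounds for $F$ imply $C^\infty$-bounds for $\tw$.
\end{theorem}

For $p>0$ we have $LS^p=pS^p(L\log S+p|d\log S|^2_h)$. Since $S\geq c$ and $\int LS^p=0$, inequality \eqref{logS} gives
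\begin{equation}\label{cacc}
LS^p\geq-Cp\,S^{p+1}\,,\qquad \int S^{p-2}|dS|_h^2\leq\frac Cp\int S^{p+1}\,.
\end{equation}

The next proposition is well known \cite{Do,W}, and we recall its proof.

\begin{prop}\label{cont}
Equation \eqref{CY} has at most one solution. If {\rm (D)} and {\rm (H)} hold, it has one for every $F$ satisfying \eqref{norm}.
\end{prop}
\begin{proof}
If $\tw_1,\tw_2$ are solutions, then $(\tw_1-\tw_2)\wedge(\tw_1+\tw_2)=0$. Hence the exact form $\tw_1-\tw_2$ is anti-self-dual for the metric of $\tw_1+\tw_2$, and it vanishes.

For existence consider the data $tF+c_t$, $t\in[0,1]$, with $c_t\in\R$ fixed by \eqref{norm}. The set of $t$ for which a solution $\tw$ exists contains $0$ and is closed by (D). By (H) the harmonic self-dual forms of $\tg$ are $\R\tw\oplus\mathcal Z_J^-$. So if $\int_Mf\tw^2=0$, then $f\tw$ is the $\tg$-self-dual part of a unique exact form, which is $J$-invariant. This says that, in H\"older spaces, $\gamma\mapsto2\tw\wedge\gamma$ is an isomorphism from exact $J$-invariant $2$-forms to exact $4$-forms. Openness follows from the inverse function theorem and elliptic regularity.
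\end{proof}

\section{Scalar reduction of equation \eqref{CY}}\label{secred}
If $N\neq0$, one cannot expect that $\tw=\omega+dd^c\varphi$. Following Weinkove \cite{W} we add a remainder $da$. The $1$-form $a$ is obtained from $\varphi$ by a singular integral operator of order zero, so even a $C^0$-bound for $\varphi$ would not bound it by linear theory. We show that the positivity of $\tw$ does, whatever its volume form is.

\begin{prop}\label{reduction}
There is a smooth $1$-form $a$ such that
$$
\tw=\omega+dd^c\varphi+da\,,\qquad \|a\|_{C^0}\leq C_0\|N\|_{C^1}\,.
$$
\end{prop}
\begin{proof}
Set $\nu=\|N\|_{C^1}$ and write $\approx$ for equality up to an error bounded by $C_0\nu$. The density lemma in the appendix, with $K=1$, gives
\begin{equation}\label{morrey}
\int_{B(x,r)}S\leq C_0r^2\,.
\end{equation}
From \eqref{morrey}, \eqref{green} and $\int d(x,\cdot)^{-2}d(\cdot,z)^{-3}\leq C_0\,d(x,z)^{-1}$ we obtain
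\begin{equation}\label{errors}
\int d(x,\cdot)^{-1}S\leq C_0\,,\qquad\int d(x,\cdot)^{-2}|d\varphi|\leq C_0\,,\qquad\int|\varphi|\leq C_0\,.
\end{equation}

\medskip\noindent{\em Step 1: the kernel.}
The form $\eta=\tw-\omega-dd^c\varphi$ is exact and, by \eqref{ddc}, $\eta^+=\frac12\,d\varphi\circ JN$. Since $\eta$ is closed, $d^*\eta=2d^*\eta^+$. Therefore $\eta=da$, where $a$ is the image of $2d^*\eta^+$ under the Green operator of the Hodge Laplacian.

Fix $x\in M$ and a unit vector $v\in T_xM$. Let $y\in T_xM$ be normal coordinates at $x$, and let $\chi(y)\in[0,1]$ be a cut-off function supported in a ball of fixed radius and equal to $1$ on the ball of half that radius. We have $a(v)=2\int\langle\eta^+,d\Theta\rangle$, where the Green form $\Theta$ associated with $v$ has the standard expansion
$$
d\Theta=-\chi\,\frac{y^\flat\wedge v^\flat}{2\pi^2|y|^4}+O\big(d(x,\cdot)^{-2}\big)\,.
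$$
Freezing the coefficients of $g$ and $JN$ at $x$ and using \eqref{errors}, we find
$$
a(v)\approx-\frac1{2\pi^2}\,\mathcal I\,,\qquad \mathcal I=\int\chi\,\frac{d\varphi(Ry)}{|y|^4}\,dy\,,\qquad Ry=J_xN_x(y,v)\,.
$$

\medskip\noindent{\em Step 2: from $\varphi$ to $\tw$.}
The map $R$ anticommutes with $J_x$. Hence ${\rm tr}\,R=0$ and $q(y)=\langle Ry,y\rangle$ satisfies $q(J_xy)=-q(y)$. So $q={\rm Re}\,Q$ for a holomorphic quadratic form $Q$ on $(T_xM,J_x)$, with $|Q|\leq C_0\nu|y|^2$. For the Euclidean metric we have, away from the origin,
$$
{\rm div}\big(|y|^{-4}Ry\big)=-4q|y|^{-6}\,,\qquad\Delta\big(q|y|^{-4}\big)=-8q|y|^{-6}\,.
$$
Thus $Z=|y|^{-4}Ry-\frac12\nabla(q|y|^{-4})$ is divergence free. Its flux through the spheres centred at the origin vanishes, because $\langle Z,y\rangle=2q|y|^{-4}$. Consequently
$$
\int\chi\,d\varphi(Z)\,dy=-\int\varphi\,d\chi(Z)\,dy\approx0\,.
$$
Let $\omega_x$ be the constant form which agrees with $\omega$ at $x$. Since $\chi q|y|^{-4}\in W^{1,1}$, we can integrate by parts, and \eqref{errors} gives
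$$
2\,\mathcal I\approx\int g\big(d\varphi,d(\chi q|y|^{-4})\big)=-\int\chi q|y|^{-4}(S-2)\approx-{\rm Re}\int_M\chi\,Q|y|^{-4}\,\omega_x\wedge\tw\,.
$$

\medskip\noindent{\em Step 3: the cancellation.}
Here $\partial,\bar\partial$ refer to the constant structure $J_x$. Put $\ell=\log|y|^2$ and $\kappa=Q/|y|^2$, so that $|\kappa|\leq C_0\nu$. From
$$
2|y|^{-2}\omega_x=i\partial\bar\partial\ell+i\partial\ell\wedge\bar\partial\ell\,,\qquad\bar\partial\kappa=-\kappa\,\bar\partial\ell
$$
we get, away from the origin,
\begin{equation}\label{key}
2Q|y|^{-4}\omega_x=2\kappa\,i\partial\bar\partial\ell+d(i\kappa\,\partial\ell)-i\partial\kappa\wedge\partial\ell\,.
\end{equation}
We integrate each term against $\chi\tw$. As $\tw$ is smooth and closed, Stokes' theorem gives $\int_M\chi\,d\lambda\wedge\tw=-\int_Md\chi\wedge\lambda\wedge\tw$ for every $1$-form $\lambda$ whose coefficients are smooth off the origin and homogeneous of degree $-1$. Therefore
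$$
\int_M\chi\,d(i\kappa\,\partial\ell)\wedge\tw\approx0\,,\qquad\Big|\int_M\chi\,i\partial\bar\partial\ell\wedge\tw\Big|\leq C_0\,.
$$
Since $J=J_x+O(|y|)$, the form $\tw$ differs by $O(|y|S)$ from a form which is positive and of type $(1,1)$ for $J_x$. Now $\partial\kappa\wedge\partial\ell$ has type $(2,0)$ and $i\partial\bar\partial\ell\geq0$. Hence, dividing $4$-forms by $dV$,
$$
|\partial\kappa\wedge\partial\ell\wedge\tw|\leq C_0\nu|y|^{-1}S\,,\qquad|i\partial\bar\partial\ell\wedge\tw|\leq i\partial\bar\partial\ell\wedge\tw+C_0|y|^{-1}S\,.
$$
By \eqref{errors}, the first and the third term of \eqref{key} also contribute at most $C_0\nu$. We conclude that $a(v)\approx0$.
\end{proof}

From now on we write $a=J\theta$ and $\tau=\|\theta\|_{C^0}$, so that
$$
\tau\leq C_0\|N\|_{C^1}\,,\qquad|\theta|_h^2\leq\tau^2S\,.
$$
Wedging $\tw=\omega+dJ(d\varphi+\theta)$ with $K\tw$ and integrating, we obtain the scalar equation for $\varphi$ in weak form:
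\begin{equation}\label{scalar}
\int KS=2\int Ke^F+\int h(dK,d\varphi+\theta)\qquad\mbox{for every }K\in C^\infty(M)\,.
\end{equation}

\section{Proof of theorem \ref{general}}\label{secproof}
We start with a small gain of integrability for $S$. Set $A'=A+2$, with $A$ as in \eqref{logS}.

\begin{lemma}\label{gain}
If $0<p\leq4$ and $p(A'\tau)^2\leq4$, then
\begin{equation}\label{Sp}
\int S^{1+p}\leq C\int e^{-pA'\varphi}\,.
\end{equation}
In particular there is $\sigma\in(0,1]$, depending only on $(\omega,J)$, such that $\int S^{1+\sigma}\leq C$.
\end{lemma}
\begin{proof}
Let $w=\log S-A'\varphi$ and $K=e^{pw}$. By \eqref{logS} and \eqref{scalar},
$$
\int h(dK,dw)\leq-2\int KS+C\int K+A'\int h(dK,\theta)\,.
$$
On the other hand,
$$
A'h(dK,\theta)-h(dK,dw)=pK\big(A'h(dw,\theta)-|dw|_h^2\big)\leq\tfrac14p(A'\tau)^2KS\leq KS\,.
$$
Hence $\int KS\leq C\int K$, and Young's inequality gives $\int S^{1+p}e^{-pA'\varphi}\leq C\int e^{-pA'\varphi}$. Since $\varphi\leq C_0$ by \eqref{green}, we get \eqref{Sp}.

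Finally, $-\varphi(x)\leq C_0\int d(x,\cdot)^{-2}S$. The Riesz potential of a function satisfying \eqref{morrey} is exponentially integrable \cite[lemma 7.20]{GT}, so $\int e^{-c_0\varphi}\leq C_0$. The last assertion follows by taking $p$ small.
\end{proof}

\begin{lemma}\label{C0}
$\|\varphi\|_{C^0}\leq C$.
\end{lemma}
\begin{proof}
We have to bound $\psi=-\varphi$ from above. Let $p\geq1$ and $K=e^{p\psi}$. For a smooth $\zeta\geq0$, equation \eqref{scalar} applied to $\zeta K$ gives
$$
\begin{aligned}
\frac1p\int KL\zeta&=\int K\,h(d\zeta,d\varphi)\\
&=\int\zeta K(S-2e^F)-\int K\,h(d\zeta,\theta)+p\int\zeta K\,h(d\varphi,d\varphi+\theta)\\
&\geq-\int\big(C\zeta+\tau|d\zeta|+\tfrac14p\tau^2\zeta\big)KS\,.
\end{aligned}
$$
So the density lemma applies with $P=Cp$. Setting $Z(p)=\int e^{p\psi}S$, the probability measure $m_p=Z(p)^{-1}e^{p\psi}S\,dV$ satisfies
\begin{equation}\label{mp}
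m_p(B(x,s))\leq Cp^2s^2\,.
\end{equation}

For $0<r\leq1$ let
$$
\psi_r(x)=\int\min\{\G(x,\cdot),r^{-2}\}\,S\,,\qquad D(r)=\max_M\psi_r\,.
$$
Then $D(1)\leq C_0$ and $\psi_r$ increases to $\psi$ as $r\to0$. By \eqref{green}, $\psi_r$ has Lipschitz constant at most $C_0r^{-3}$ and
$$
\psi(x)-\psi_r(x)\leq C_0\sum_ss^{-2}\int_{B(x,s)}S\,,
$$
where $s$ runs over the powers of $2$ not exceeding $C_0r$. We integrate with respect to $m_p$ and split each inner integral according to whether $S\leq1/s$ or $S>1/s$. Fubini's theorem, \eqref{mp} and lemma \ref{gain} yield
$$
\int_M(\psi-\psi_r)\,dm_p\leq C\sum_s\Big(s+p^2\int_{\{S>1/s\}}S\Big)\leq Cp^2r^\sigma\,.
$$
The function $\log Z$ is convex, with derivative $\int_M\psi\,dm_p$. Therefore
$$
\log Z(p)\leq\log Z(0)+p\big(D(r)+Cp^2r^\sigma\big)\,.
$$
On the other hand $\psi\geq\psi_{r/2}\geq D(r/2)-C_0r$ on a ball of radius $r^4$, whence
$$
\log Z(p)\geq p\big(D(r/2)-C_0r\big)+16\log r-C\,.
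$$
Choosing $p=r^{-\sigma/3}$ we obtain $D(r/2)\leq D(r)+Cr^{\sigma/3}(1+|\log r|)$. Summing over $r=2^{-j}$, $j\geq0$, gives $\psi\leq C$.
\end{proof}

Next we establish the spectral gap.

\begin{lemma}\label{gap}
Every $f\in C^\infty(M)$ satisfies
\begin{equation}\label{hardy}
\int f^2S\leq C\int|df|_h^2+C\int f^2\,.
\end{equation}
If $\int f=0$, the last term can be omitted.
\end{lemma}
\begin{proof}
Let $\delta=(1+\tau^2)^{-1}$, $\xi=d\varphi+\theta$ and $K=f^2e^{-\delta\varphi}$. Then
$$
e^{\delta\varphi}h(dK,\xi)=2f\,h(df,\xi)+\delta f^2h(\theta,\xi)-\delta f^2|\xi|_h^2\leq\frac2\delta|df|_h^2+\frac12f^2S\,.
$$
Inserting this in \eqref{scalar} and using lemma \ref{C0} we obtain \eqref{hardy}.

Assume now $\int f=0$ and put $\mathcal E=\int|df|_h^2$. By \eqref{h}, $|df|\leq C\sqrt S\,|df|_h$. The $L^1$ Poincar\'e and Sobolev inequalities of $g$, together with \eqref{hardy}, give
$$
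\|f\|_{L^1}^2\leq C\mathcal E\,,\qquad\|f^2\|_{L^{4/3}}\leq C\int\big(|f||df|+f^2\big)\leq C\big(\mathcal E+\|f\|_{L^2}^2\big)\,.
$$
Interpolating $L^2$ between $L^1$ and $L^{8/3}$ we get $\|f\|^2_{L^2}\leq C\mathcal E$.
\end{proof}

Moser's iteration with the Sobolev inequality of $g$ starts only above the exponent $4$. The following lemma allows us to reach that range from any exponent above $2$. It is a variant of the Hodge index argument used on complex surfaces by Buchdahl \cite{Bu} and by Forn{\ae}ss and Sibony \cite{FS}. We set $\Lambda=2+\sup_MS$.

\begin{lemma}\label{index}
For every $p\geq1$ we have $\int S^{2p}\leq C\log\Lambda\,\big(\int S^{p+1}\big)^2$, where $C$ depends also on $p$.
\end{lemma}
\begin{proof}
Let $K=S^p$ and $m=\int KS\geq c$. By \eqref{cacc}, $LK\geq-CKS$. Since $\int LK=0$, it follows that $\int|LK|\leq Cm$. Moreover the density lemma gives $\int_{B(x,r)}KS\leq Cmr^2$.

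Let $u(x)=-\int\G(x,\cdot)KS$, so that $\Delta_gu=KS-\bar m$ with $\bar m=m/{\rm Vol}_g(M)$. We use $KS\leq\Lambda^{p+1}$ on $B(x,\Lambda^{-(p+1)/2})$ and the density bound on the dyadic annuli outside this ball. This gives
$$
\|u\|_{C^0}\leq Cm\log\Lambda\,,\qquad\int|du|^2=-\int u\,\Delta_gu\leq Cm^2\log\Lambda\,.
$$
By \eqref{ddc}, the form $\eta=K\tw-dd^cu$ has self-dual part $\eta^+=\frac12\bar m\,\omega-\frac12d^cu\circ N$. As $\int_M(dd^cu)^2=0$, we have
$$
2\int K^2e^F-2\int u\,LK=\int_M\eta\wedge\eta\leq\int|\eta^+|^2\leq Cm^2\log\Lambda\,,
$$
and the statement follows from $|\int u\,LK|\leq Cm^2\log\Lambda$.
\end{proof}

\begin{proof}[Proof of theorem $\ref{general}$]
Parts 1 and 2 are lemmas \ref{C0} and \ref{gap}. Part 3 follows from \eqref{Sp}, lemma \ref{C0} and $A'\tau\leq C_0\|N\|_{C^1}$.

For part 4 put $I(t)=\int S^t$ and let the constants depend also on $q$ and on a bound for $I(q)$. Lemma \ref{index} reads $I(2t-2)\leq C\log\Lambda\;I(t)^2$, and the map $t\mapsto2t-2$ doubles $t-2$. After finitely many steps we find $t_0>4$ and $k$, depending only on $q$, such that $I(t_0)\leq C(\log\Lambda)^k$.

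For $t\geq4$, \eqref{h} and \eqref{cacc} with $p=t-1$ give $\int|dS^{(t-2)/2}|^2\leq Ct\,I(t)$. By the embedding $W^{1,2}\subset L^4$,
$$
I(2t-4)\leq Ct^2I(t)^2
$$
with $C$ independent of $t$. Iterating along $t_j=4+2^j(t_0-4)$ we get $I(t_j)^{2^{-j}}\leq CI(t_0)$, and in the limit
$$
\big(\sup_MS\big)^{t_0-4}\leq C(\log\Lambda)^k\,.
$$
This bounds $\Lambda$.
\end{proof}

\section{Solvability of the Calabi--Yau equation}\label{secappl}
\subsection{The equation near K\"ahler structures}

\begin{proof}[Proof of theorem $\ref{stab}$]
The constant $c_0$ in theorem \ref{general} does not depend on $F$ and is uniform near the given K\"ahler structure. So there is a neighbourhood $\mathcal U$ of that structure on which $2\|N\|^2_{C^1}\leq c_0$. For $(\omega,J)\in\mathcal U$, part 3 of theorem \ref{general} bounds $\int S^3$, part 4 bounds $S$, and theorem \ref{TWY} gives (D). The last assertion is proposition \ref{cont}.
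\end{proof}

\subsection{The equation on nilmanifolds}
Let $M=\Gamma\backslash G$, $J$ and $\omega$ be as in theorem \ref{nil}, and let $\mathfrak g$ be the Lie algebra of left-invariant vector fields. Averaging the coefficients of a form in an invariant frame commutes with $d$, and by Nomizu's theorem \cite{No} it induces the identity in cohomology. It also preserves compatibility with $J$. Changing $F$ accordingly, we may therefore assume that $\omega$ is invariant.

Choose a basis $e_1,\dots,e_4$ of $\mathfrak g$ such that
$$
[Y,e_i]=\sum_{j<i}\alpha_i^j(Y)\,e_j\qquad\mbox{for every }Y\in\mathfrak g\,,
$$
where the $\alpha_i^j$ are invariant $1$-forms. Given a solution $\tw$ to \eqref{CY}, we define on $M$
$$
u_{jk}=\tw(e_j,e_k)\,,\qquad b_i=\iota_{e_i}\tw\,,\qquad\gamma_i=\sum_{j<i}\alpha_i^j\wedge b_j\,,\qquad\beta_i=db_i-\gamma_i\,.
$$
The $\tg$-norms of $e_i$, $b_i$ and $\alpha_i^j$ are at most $C\sqrt S$. Hence $|\gamma_i|_{\tg}\leq CS$. Furthermore $cS\leq\sum|u_{jk}|\leq CS$. We write $(l,m)\prec(j,k)$ if $l\leq j$, $m\leq k$ and $l+m<j+k$.

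The forms $\beta_i$ are the derivatives of $\tw$ along the local symmetries of $(\omega,J)$. In particular they solve the linearized equation.

\begin{lemma}\label{linear}
Each $\beta_i$ is $J$-invariant and satisfies
\begin{equation}\label{beta}
2\beta_i\wedge\tw=(e_iF)\,\tw^2\,,\qquad d\beta_i=\sum_{j<i}\alpha_i^j\wedge\beta_j\,.
\end{equation}
Moreover
\begin{equation}\label{du}
|du_{jk}|_{\tg}\leq C\sqrt S\,\Big(1+|\beta_j|_{\tg}+|\beta_k|_{\tg}+\sum_{(l,m)\prec(j,k)}|u_{lm}|\Big)\,.
\end{equation}
\end{lemma}
\begin{proof}
We work on $G$. A right-invariant vector field $X=\sum x^ie_i$ preserves $J$ and $\omega$ and commutes with $\mathfrak g$. The last condition reads $dx^j=-\sum_{i>j}x^i\alpha_i^j$. Thus
$$
\Lie_X\tw=d\Big(\sum x^ib_i\Big)=\sum x^i\beta_i\,.
$$
This form is closed and $J$-invariant, and $2\Lie_X\tw\wedge\tw=(XF)\,\tw^2$. Since the value of $X$ at a given point is arbitrary, the first assertions follow.

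If $X'$ is another right-invariant field, then
$$
d\big(\tw(X,X')\big)=\iota_X\Lie_{X'}\tw-\iota_{X'}\Lie_X\tw-\iota_{[X,X']}\tw\,.
$$
At a point where $X=e_j$ and $X'=e_k$, we have $[X,X']=-[e_j,e_k]$ and the left-hand side equals $du_{jk}-\sum_{l<j}u_{lk}\alpha_j^l-\sum_{m<k}u_{jm}\alpha_k^m$. This proves \eqref{du}.
\end{proof}

For $\epsilon\in(0,1]$ we set
$$
I=\int S^{2+\epsilon}\,,\qquad E_i=\int S^\epsilon|\beta_i|^2_{\tg}\,,\qquad U_{jk}=\int S^{1+\epsilon}|u_{jk}|\,.
$$
In what follows $C$ does not depend on $\epsilon$. Note that $\int S^\epsilon\leq C$ and, by \eqref{cacc},
\begin{equation}\label{dS}
\int S^{\epsilon-1}|dS|^2_{\tg}\leq CI\,.
\end{equation}

\begin{lemma}\label{triangular}
For every $\delta\in(0,1)$ we have
\begin{align}
E_i&\leq C\Big(1+\epsilon I+\sum_{j<i}\sqrt{IE_j}+\sum_{j,k<i}U_{jk}\Big)\,,\label{Ei}\\
U_{jk}&\leq C(\delta+\epsilon)I+C\sqrt I+\frac C\delta\Big(1+E_j+E_k+\sum_{(l,m)\prec(j,k)}U_{lm}\Big)\,,\label{Ujk}
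\end{align}
with $C$ independent of $\delta$.
\end{lemma}
\begin{proof}
By lemma \ref{linear}, the $\tg$-self-dual part of $\beta_i$ is $\frac12(e_iF)\,\tw$, which has bounded $\tg$-norm. Hence
$$
cE_i\leq C-\int_MS^\epsilon\,\beta_i\wedge\beta_i\,.
$$
We have $\beta_i\wedge\beta_i=db_i\wedge(\beta_i-\gamma_i)+\gamma_i\wedge\gamma_i$ and $d(\beta_i-\gamma_i)=2d\beta_i$. So, by Stokes' theorem,
$$
\int_MS^\epsilon\beta_i\wedge\beta_i=-\int_MdS^\epsilon\wedge b_i\wedge(\beta_i-\gamma_i)+2\int_MS^\epsilon\,b_i\wedge d\beta_i+\int_MS^\epsilon\gamma_i\wedge\gamma_i\,.
$$
In absolute value, the first term on the right is at most $C\epsilon\sqrt I(\sqrt{E_i}+\sqrt I)$ by \eqref{dS}, and the second is at most $C\sum_{j<i}\sqrt{IE_j}$ by \eqref{beta}. For the third, contracting \eqref{CY} twice gives
$$
b_j\wedge b_k=u_{jk}\,\tw-\tfrac12e^F\iota_{e_k}\iota_{e_j}\omega^2\,,
$$
so that $|\gamma_i\wedge\gamma_i|\leq C(1+S\sum_{j,k<i}|u_{jk}|)$. Absorbing the term containing $\sqrt{E_i}$ we obtain \eqref{Ei}.

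To prove \eqref{Ujk} we use the spectral gap. Let $\mu=(u_{jk}^2+\delta^2S^2)^{1/2}$ and $f=(S^\epsilon\mu)^{1/2}$. Since $\delta S\leq\mu\leq CS$ and $|d\mu|_{\tg}^2\leq|du_{jk}|_{\tg}^2+\delta^2|dS|_{\tg}^2$, we have
$$
|df|_h^2\leq CS^{\epsilon-1}\Big((\epsilon^2+\delta)|dS|_{\tg}^2+\delta^{-1}|du_{jk}|_{\tg}^2\Big)\,.
$$
Moreover $U_{jk}\leq\int f^2S$ and $\int f^2\leq C\int S^{1+\epsilon}\leq C\sqrt I$. Now \eqref{Ujk} follows from \eqref{hardy}, \eqref{dS}, \eqref{du} and $u_{lm}^2\leq CS|u_{lm}|$.
\end{proof}

\begin{proof}[Proof of theorem $\ref{nil}$]
Fix a bound for $\|F\|_{C^2}$. Call a non-negative quantity $W=W(\epsilon,\tw)$ {\em negligible} if for every $\eta>0$ there are $\epsilon_\eta,C_\eta>0$ such that
$$
W\leq\eta I+C_\eta
$$
for all $\epsilon\leq\epsilon_\eta$ and all solutions $\tw$ whose datum satisfies the fixed bound. The quantities $1$, $\epsilon I$ and $\sqrt I$ are negligible. Sums and constant multiples of negligible quantities are negligible, and if $W$ is negligible then so is $\sqrt{IW}$.

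We show by induction on $i$ that $E_j$ and $U_{jk}$ are negligible for $j,k\leq i$, the case $i=0$ being empty. If this is true for $i-1$, then $E_i$ is negligible by \eqref{Ei}. For $j,k\leq i$ we then argue by induction on $j+k$. The expression in the last parenthesis of \eqref{Ujk} is negligible, and so is $U_{jk}$, as one sees by choosing first $\delta$ and then $\epsilon_\eta$.

Since $I\leq C\sum U_{jk}$, the quantity $I$ is itself negligible. Taking $\eta=\frac12$ we find $\epsilon>0$, independent of the solution, such that $\int S^{2+\epsilon}\leq C$. Part 4 of theorem \ref{general} and theorem \ref{TWY} give (D).

It remains to check (H). By Nomizu's theorem the $g$-harmonic forms are invariant. So every harmonic self-dual form is the sum of a constant multiple of $\omega$ and of a $J$-anti-invariant form, which is then closed. Hence $\dim\mathcal Z_J^-=b^+(M)-1$, and proposition \ref{cont} concludes the proof.
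\end{proof}

\section{Remarks}
In \cite{TW,FLSV,BFV1,BFV2} the invariance of $F$ is used to turn \eqref{CY} into a single equation on a torus of dimension two or three. In the proof of theorem \ref{nil} only the symmetries of $(\omega,J)$ are used, and they need not descend to $M$. Nilpotency makes the errors due to their monodromy triangular, as in lemma \ref{triangular}. By uniqueness, the theorem extends to every almost K\"ahler manifold which is finitely covered by a nilmanifold with an invariant structure. The argument does not apply to torus bundles with hyperbolic monodromy.

Theorem \ref{stab} does not follow from the implicit function theorem or from \cite{W}, both of which produce a neighbourhood depending on $F$. The uniformity comes from the fact that $F$ enters neither the bound of proposition \ref{reduction} nor the constant $A$ in \eqref{logS}.

Finally, the exponent $2$ in part 4 of theorem \ref{general} is the threshold $n(n-1)$, for $n=2$, in the local regularity theorem of B{\l}ocki and Dinew \cite{BD} for the complex Monge--Amp\`ere equation, where it is sharp. For an arbitrary almost K\"ahler structure, theorem \ref{general} bounds $\tw$ in $L^{1+p}$ for some $p>0$ and shows that (D) is equivalent to a bound in $L^q$ for some $q>2$.

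\section*{Appendix: A density estimate}
The following is a version of the monotonicity formula of Lelong and Skoda \cite{Sk}. The test function is a regularization of Chirka's function $\log|y|+A|y|$ (see \cite{IR}). We use the notation of section \ref{secprel}.

\begin{density}
Let $P\geq1$ and let $K\geq0$ be a smooth function such that
\begin{equation}\label{hyp}
\int K\Big(L\zeta+\big(P^2\zeta+P|d\zeta|\big)S\Big)\geq0
\end{equation}
for every smooth $\zeta\geq0$. Then for all $x\in M$ and $r>0$
$$
\int_{B(x,r)}KS\leq C_0P^2r^2\int KS\,.
$$
\end{density}
\begin{proof}
Let $R=\delta/P$, where $\delta>0$ is small and depends only on $(\omega,J)$. We may assume $r\leq R/2$. Set $t=d(x,\cdot)$ and $\rho=(t^2+r^2)^{1/2}$. In terms of the Levi-Civita connection of $g$,
$$
|Lu-h^{ij}\nabla_i\nabla_ju|\leq C_0S|du|\,,\qquad{\rm tr}_gh=2S\,.
$$
Hence on $B(x,R)$ we have $L\rho^2\geq(4-C_0t)S$, while $|d\rho|_h^2\leq St^2/\rho^2$ by \eqref{h}. For small $\delta$ it follows that
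$$
L\rho=\frac{\frac12L\rho^2-|d\rho|_h^2}{\rho}\geq\frac S{2\rho}\,,\qquad
L\log\rho=\frac{\frac12L\rho^2-2|d\rho|_h^2}{\rho^2}\geq\frac{2r^2S}{\rho^4}-\frac{C_0S}\rho\,.
$$
On the same ball $\rho\leq2R$, so the function $v=\log(2R/\rho)+2-\rho/R$ satisfies $0\leq v\leq6R/\rho$ and $|dv|\leq3/\rho$. Therefore
$$
Lv+\big(P^2v+P|dv|\big)S\leq-\frac{2r^2S}{\rho^4}+\frac S\rho\Big(C_0-\frac P{2\delta}+6P\delta+3P\Big)\leq-\frac{2r^2S}{\rho^4}\,,
$$
provided $\delta$ is small enough.

Now take $\zeta=\chi(t/R)\,v$, where $\chi\geq0$ is a fixed cut-off function, supported in $[0,1)$ and equal to $1$ on $[0,\frac12]$. On the annulus $R/2\leq t\leq R$ we have $|\nabla^k\zeta|\leq C_0R^{-k}$ for $k\leq2$, so the integrand in \eqref{hyp} is at most $C_0R^{-2}KS$ there. Since $\rho^4\leq4r^4$ on $B(x,r)$, we conclude that
$$
\frac1{2r^2}\int_{B(x,r)}KS\leq\int_{B(x,R/2)}\frac{2r^2KS}{\rho^4}\leq\frac{C_0}{R^2}\int KS\,,
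$$
which is the statement.
\end{proof}

\end{document}
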